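# Soliton resolution for non-integrable perturbations of the focusing modified KdV equation

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In this paper we determine the long-time behavior, on the whole line, of a class of large solutions of

$$u_t+(u_{xx}+f(u))_x=0,\qquad f(u)=2u^3+g(u),\tag{1.1}$$

where $g$ is smooth and small, and $g(u)=O(u^5)$ as $u\to0$. Up to scaling and a change of frame, this covers every smooth odd nonlinearity near the cubic one. For $g=0$, (1.1) is the focusing modified KdV equation (mKdV). We show that the solution splits into solitary waves of (1.1) and a decaying exact solution of mKdV (see Theorem 1.11 below). The data need not be small or close to a multi-soliton. In particular, every smooth, exponentially localized, bell-shaped pulse is allowed, apart from a discrete set of values of its area (see Corollary 1.15).

The proof rests on an a priori bound for a Riemann–Hilbert problem (RHP), which gives the linear rate of decay, up to a logarithm, from only half a derivative of the reflection coefficient (see Decay Lemma 1.9). This much regularity can be propagated by (1.1) once the solitary waves have been cut away.

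We first recall some scattering theory (see [AKNS], [W], [CL]). For real $v\in L^1(\mathbb R)$ consider the Zakharov–Shabat system

$$\psi_x=\begin{pmatrix}-ik&v\\-v&ik\end{pmatrix}\psi.\tag{1.2}$$

Write its fundamental matrix as $\operatorname{diag}(e^{-ikx},e^{ikx})\,m(x,k)$, so that

$$m_x=vJm,\qquad m(-\infty,k)=I,\qquad J=\begin{pmatrix}0&e^{2ikx}\\-e^{-2ikx}&0\end{pmatrix}.$$

Let $H_\pm\subset L^2(\mathbb R)$ be the Hardy spaces of the half-planes $\mathbb C_\pm$, and let $P_\pm$ be the orthogonal projections onto them. The following facts are standard.

**(1.3)** For real $k$ we have $m(x,k)\in SU(2)$, and
$$S(v)=m(+\infty,k)=\begin{pmatrix}a&-\bar b\\ b&\bar a\end{pmatrix}.$$
The function $a$ is bounded and analytic in $\mathbb C_+$ and tends to $1$ at infinity. If $\operatorname{supp}v\subset[-R,R]$, the Fourier transforms of $a-1$ and $b$ are supported in $[-4R,4R]$. Under mKdV, $a$ is constant and $b$ is multiplied by $e^{8ik^3t}$. The soliton $\pm2\kappa\operatorname{sech}2\kappa(x-x_0-4\kappa^2t)$ has $b=0$ and $a=(k-i\kappa)/(k+i\kappa)$.

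**(1.4)** The derivative of $S$ in the direction $q$ is $S\int q\,m^{-1}Jm\,dx$.

We call a real Schwartz function $v$ *solitonless* if $a$ has no zeros in $\overline{\mathbb C_+}$. In that case we set $r=b/a$.

**(1.5)** For $n\ge0$, mKdV conserves a functional $E_n(v)=\|\partial^nv\|_2^2+\int p_n(v,\dots,\partial^{n-1}v)\,dx$, where $p_n$ is a polynomial with no terms of degree less than four. Bounds on $E_0,\dots,E_n$ give a bound on $\|v\|_{H^n}$. If $v$ is solitonless, then
$$E_n(v)=\frac{4^n}{\pi}\int k^{2n}\log|a|^{-2}\,dk\ \ge\ \frac{4^n}{\pi}\|k^nb\|_2^2.$$

**(1.6)** Let $v$ be solitonless, fix $x$, and set $\rho=re^{2ikx}$. Write the solution of (1.2) asymptotic to $(0,e^{ikx})^T$ at $+\infty$ as $e^{ikx}(\bar B,A)^T$. Then $|A|^2+|B|^2=1$, and $(A,B)$ solves the RHP
$$A-1\in H_+,\qquad B\in H_-,\qquad \rho A-B\in H_+,\qquad A-1+\bar\rho B\in H_-.$$
Moreover $v(x)=-\frac1\pi\int\rho A\,dk$.

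Let $\mathcal B$ be the algebra of functions with finite norm

$$\|F\|_{\mathcal B}=\|F\|_\infty+\|F\|_2+\sup_{\eta\ne0}|\eta|^{-1/2}\|F(\cdot+\eta)-F\|_2.\tag{1.7}$$

It contains the Sobolev space $H^{3/5}$. Multiplication by the characteristic function of an interval is bounded on $\mathcal B$, uniformly in the interval. The decay rate of the Airy kernel is

$$\ell=\ell(t,x)=t^{-1/4}\,(t^{1/3}+|x|)^{-1/4}.\tag{1.8}$$

**Decay Lemma 1.9.** *Let $v$ and $v'$ be solitonless, with reflection coefficients $r$ and $r'$.*

*(i) If $t\ge2$ and $\|re^{-8ik^3t}\|_{\mathcal B}\le M$, then $|v(x)|\le C(M)\,\ell(t,x)\log(t+|x|)$ for all $x$.*

*(ii) $\|v-v'\|_\infty\le\frac1\pi\|r-r'\|_1$.*

**Definition 1.10.** A real function $u_0$ is *regular* if

- for some $\beta_0>0$, $\cosh(\beta_0x)\,u_0\in H^n$ for all $n$;
- its coefficient $a$ has no real zeros;
- the zeros of $a$ in $\mathbb C_+$ are simple and purely imaginary.

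We denote these zeros by $i\kappa_1,\dots,i\kappa_N$, where $0<\kappa_1<\dots<\kappa_N$ and $N\ge0$.

The conditions on $a$ are open. They allow any number of solitons, of either sign, and radiation of any size. They exclude breathers.

A *solitary wave* of (1.1) is a solution $Q(x-x_0-ct)$, where $Q\neq0$ is even, decays at infinity, and satisfies $Q''+f(Q)=cQ$.

**Theorem 1.11.** *Let $u_0$ be regular. There are $L,\varepsilon>0$ with the following property. Suppose that $g\in C^\infty(\mathbb R)$ is real, $g(u)=O(u^5)$ as $u\to0$, $u(0)$ is a real Schwartz function, and*

$$\|g\|_{C^{702}[-L,L]}+\|\cosh(\beta_0x)(u(0)-u_0)\|_{H^{700}}\le\varepsilon.\tag{1.12}$$

*Then the solution $u$ of (1.1) is global. There are solitary waves $Q_j(x-x_j-c_jt)$ of (1.1), with $0<c_1<\dots<c_N$, and a solution $v_\infty$ of mKdV, such that*
$$u_{\rm rad}(t,x)=u(t,x)-\sum_{j=1}^NQ_j(x-x_j-c_jt)$$
*satisfies, for all $t\ge2$ and $x\in\mathbb R$,*

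$$|u_{\rm rad}(t,x)|+|v_\infty(t,x)|\le C\,\ell(t,x)\log(t+|x|),\tag{1.13}$$

$$\|u_{\rm rad}(t)-v_\infty(t)\|_\infty\le Ct^{-5/8},\qquad \|u_{\rm rad}(t)-v_\infty(t)\|_2\le Ct^{-1/8}.\tag{1.14}$$

*As the left side of (1.12) tends to zero, $c_j\to4\kappa_j^2$.*

In particular $\|u_{\rm rad}(t)\|_\infty\le Ct^{-1/3}\log t$. By scaling, the theorem also applies to a fixed nonlinearity, such as $f=2u^3\pm u^5$.

**Corollary 1.15.** *Let $f$ be smooth and odd, with $f'(0)=0$ and $f'''(0)=12$. Let $\varphi>0$ be nondecreasing on $x<0$ and nonincreasing on $x>0$, and let it satisfy the first condition of Definition 1.10. Suppose that $\int\varphi\notin\frac\pi2+\pi\mathbb Z$, and let $N$ be the integer nearest to $\frac1\pi\int\varphi$. Then $\varphi$ is regular. For all small $\lambda>0$, the solution of (1.1) with data $\lambda\varphi(\lambda x)$ satisfies (1.13) and (1.14) with exactly $N$ solitary waves.*

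For $g=0$, long-time asymptotics come from inverse scattering. See Schuur [S] for right half-lines, Deift and Zhou [DZ1] for the defocusing equation, and Chen and Liu [CL] for soliton resolution in the focusing case.

Without integrability, the whole-line results known to me for equations of mKdV type require small radiation. Hayashi and Naumkin [HN] and Harrop-Griffiths [HG] treat small data, the latter with short-range perturbations. Germain, Pusateri and Rousset [GPR] treat small perturbations of one mKdV soliton. The stability theorems of Pego and Weinstein [PW], Martel and Merle [MM], and Martel, Merle and Tsai [MMT] start near one solitary wave or a well-separated train, and give convergence only to the right of the radiation.

A perturbation theory for large data was developed by Deift and Zhou [DZ2] for the defocusing NLS equation, which has no solitons. Deift [D, Problem 12] asked for its extension to systems with solitons, in particular to a neighborhood of a multi-soliton, with focusing NLS as the main example. Theorem 1.11 provides this extension for mKdV. It covers a neighborhood of every multi-soliton with distinct speeds, including those whose collisions lie in the future, as well as data far from any multi-soliton.

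Several ingredients of the proof come from earlier work. The scheme of following the scattering data along the perturbed flow is that of [DZ2]. The use of an a priori $L^2$ bound together with conjugation by the solution of a scalar RHP follows [DZ1] and [DZ3, Propositions 3.2 and 3.9]; see also [Z] for the positivity argument. The stationary functional in Section 2 is of Schwinger's type. We also use Kato's smoothing estimates [K] and the linear theory of [PW].

**Remark 1.16.** The theorem does not cover data that produce breathers, or perturbations with a quadratic or quartic term. The number $\varepsilon$ depends on $u_0$. No attempt has been made to minimize the number of derivatives in (1.12) or to remove the logarithm in (1.13).

Section 2 contains the proof of the Decay Lemma. Theorem 1.11 and Corollary 1.15 are proved in Section 3.

**Remark on Notation 1.17.** The positive constants $C$ and $\gamma$ may change from line to line. We write $X\lesssim Y$ for $X\le CY$, and $\langle x\rangle=(1+x^2)^{1/2}$. For a potential considered at time $t$ we set $\tilde b=be^{-8ik^3t}$ and $\tilde r=re^{-8ik^3t}$.

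## 2. Proof of the Decay Lemma

There are four steps. We use repeatedly that $\int FG\,dk=0$ if $F,G\in H_+$ or if $F,G\in H_-$.

**Step 1 (proof of (ii)).** Let $(A,B)$ and $(A',B')$ be the solutions in (1.6) for $v$ and $v'$ at the same point $x$. Adding the identities
$$\int(\rho A-B)(A'-1)=0,\qquad \int B\,(A'-1+\bar\rho'B')=0$$
gives

$$\int\rho A=\int\big(\rho AA'+\bar\rho'BB'\big).\tag{2.1}$$

Exchange the two potentials and subtract. Then
$$-\pi\big(v(x)-v'(x)\big)=\int\Big((\rho-\rho')AA'-\overline{(\rho-\rho')}\,BB'\Big).$$
Since $|AA'|+|BB'|\le1$, this proves (ii).

**Step 2 (an a priori estimate).** For $A_0\in1+H_+$ and $B_0\in H_-$ define
$$\Phi(A_0,B_0)=\int\big(\rho A_0^2-2(A_0-1)B_0-\bar\rho B_0^2\big)\,dk,$$
and define the residuals
$$e_+=P_+(A_0-1+\bar\rho B_0),\qquad e_-=B_0-P_-(\rho A_0).$$
Put $p=A_0-A\in H_+$ and $q=B_0-B\in H_-$. By (1.6), $e_+=p+P_+(\bar\rho q)$ and $e_-=q-P_-(\rho p)$. Hence
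$$\operatorname{Re}\int(e_+\bar p+e_-\bar q)=\|p\|_2^2+\|q\|_2^2,$$
and so $\|p\|_2^2+\|q\|_2^2\le\|e_+\|_2^2+\|e_-\|_2^2$.

Since $\int(A-1)B=-\int\bar\rho B^2$, formula (2.1) with $v'=v$ gives $\Phi(A,B)=-\pi v(x)$. The part of $\Phi(A+p,B+q)$ that is linear in $(p,q)$ is
$$2\int p\,(\rho A-B)-2\int q\,(A-1+\bar\rho B)=0.$$
Therefore

$$|\pi v(x)+\Phi(A_0,B_0)|\le(1+\|r\|_\infty)\big(\|e_+\|_2^2+\|e_-\|_2^2\big).\tag{2.2}$$

**Step 3 (linear estimates).** Let $\theta=2kx+8k^3t$, so that $\rho=\tilde re^{i\theta}$. Let $\chi$ be the characteristic function of the interval $\{k:\theta'(k)<0\}$, which is empty for $x\ge0$. We claim that for $F\in\mathcal B\cap L^1$,

$$\Big|\int Fe^{i\theta}dk\Big|\lesssim\ell\log(t+|x|)\,\|F\|_{\mathcal B},\tag{2.3}$$

$$\|P_+(\chi Fe^{i\theta})\|_2^2+\|P_-((1-\chi)Fe^{i\theta})\|_2^2\lesssim\ell\,\|F\|_{\mathcal B}^2.\tag{2.4}$$

Both rest on the bound

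$$\Big|\int_Ie^{i(yk+8tk^3)}dk\Big|\lesssim t^{-1/4}(t^{1/3}+|y|)^{-1/4},\tag{2.5}$$

which holds uniformly in the interval $I$ by van der Corput's lemma. For $|y|\le t^{1/3}$ use the third derivative of the phase. For $|y|>t^{1/3}$ use the first derivative where $24tk^2\le|y|/2$, and the second derivative elsewhere.

Let $\|F\|_{\mathcal B}=1$ and write $F(k)=\int\hat F(s)e^{isk}ds$. By (1.7), $\|\hat F\|_{L^2(|s|\ge\lambda)}\lesssim\lambda^{-1/2}$. The $L^2$ norm over $|s|\le2\lambda$ of the right side of (2.5), taken at $y=2x+s$, is at most
$$C\lambda^{1/2}t^{-1/4}(t^{1/3}+|x|+\lambda)^{-1/4}.$$
Apply the Cauchy–Schwarz inequality on $|s|\le1$ and on each dyadic block $\lambda\le|s|\le2\lambda$, $\lambda\geq1$. Summing gives (2.3).

For (2.4), let $F_1$ be a mollification of $F$ at scale $\ell$ with $\operatorname{supp}\hat F_1\subset[-1/\ell,1/\ell]$. Then $\|F_1\|_\infty\lesssim1$ and $\|F-F_1\|_2^2\lesssim\ell$, so it is enough to treat $F_1$. Consider
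$$I(s)=\int\chi\,e^{i(\theta-sk)}dk.$$
As $1/\ell\le t^{1/3}+|x|$, (2.5) gives $|I(s)|\lesssim\ell$ for $|s|\le1/\ell$. For $s>0$ we have $\theta'-s\le-s$ on the support of $\chi$, and hence $|I(s)|\lesssim1/s$.

Thus the part $E$ of $\chi e^{i\theta}$ with frequencies $s\ge-1/\ell$ satisfies $\|E\|_2^2\lesssim\ell$. Since $P_+(\chi F_1e^{i\theta})=P_+(EF_1)$, this bounds the first term in (2.4). The second term is treated in the same way, with $\theta'\ge0$ and the sign of $s$ reversed.

**Step 4 (the approximate solution).** From here on constants may depend on $M$. Set
$$\omega=\chi\log(1+|r|^2),\qquad d_+=e^{-P_+\omega},\qquad d_-=e^{P_-\omega}.$$
As $\operatorname{Re}P_\pm\omega=\omega/2$, the functions $d_\pm$ are bounded. They solve the scalar RHP

$$d_\pm-1\in H_\pm,\qquad d_-=(1+\chi|r|^2)\,d_+.\tag{2.6}$$

We have $\|\omega\|_{\mathcal B}\lesssim1$. The projections $P_\pm$ commute with translations, and the exponential is Lipschitz on vertical strips. Hence $\|d_\pm-1\|_{\mathcal B}\lesssim1$, uniformly in $x$ and $t$.

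Choose
$$A_0=d_+,\qquad B_0=P_-(\chi\rho d_+)=\chi\rho d_+-e,\qquad\text{where } e=P_+(\chi\rho d_+).$$
By (2.6) the residuals are
$$e_+=-P_+(\bar\rho e),\qquad e_-=-P_-((1-\chi)\rho d_+).$$
Applying (2.4) to $F=\tilde rd_+$, we find $\|e\|_2^2+\|e_+\|_2^2+\|e_-\|_2^2\lesssim\ell$.

To compute $\Phi(A_0,B_0)$, note that $\int(d_+-1)e=0$ and $\int(d_--1)B_0=0$. Consequently
$$\int\chi|r|^2d_+e=\int(d_--d_+)e=\int(d_--1)\chi\rho d_+.$$
Expanding $\Phi$, and using $d_+=d_-$ where $\chi=0$, we obtain
$$\Phi(A_0,B_0)=\int\rho\,\big(d_+^2+\chi d_+(d_--d_+)\big)-\int\bar\rho e^2=\int\tilde r\,d_+d_-\,e^{i\theta}+O(\ell).$$
Part (i) now follows from (2.2) and (2.3). $\square$

## 3. Proof of Theorem 1.11

Multiply $g$ by a cutoff that is supported in $[-L,L]$ and equals $1$ on $[-L+1,L-1]$. For small $\varepsilon$ the new function satisfies $\|g\|_{C^{702}(\mathbb R)}\le1$ and $|\int_0^ug|\le u^4$. Conservation of mass and energy, with the Gagliardo–Nirenberg inequality, then bounds $\|u(t)\|_{H^1}$ in terms of $u_0$ alone. We choose $L$ so that this bound gives $|u|\le L-1$. The cutoff then has no effect on the solution.

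By Kato's theory [K], $u$ is global and remains a Schwartz function. Moreover $e^{\beta x}u(t)$ lies in every $H^n$ for $0<\beta\le\beta_0$ and $t>0$.

We first treat solutions without solitons, allowing a small force. The general case will be reduced to this one.

**Lemma 3.1.** *For every interval $I$,*
$$\Big\|\int_Iq\,m^{-1}Jm\,dx\Big\|_{L^2(dk)}\le C\,(1+\|v\|_{L^1(I)})^{1/2}\,\|q\|_{L^2(I)},$$
*with an absolute constant $C$.*

*Proof.* The entries of $m^{-1}Jm$ are sums of terms $e^{\pm2ikx}\mu(x,k)$, where $|\mu|\le1$ and $|\mu_x|\le2|v|$ by unitarity. On an interval $(x_0,x_1)$,
$$\int_{x_0}^{x_1}qe^{\pm2ikx}\mu\,dx=\mu(x_0,k)\int_{x_0}^{x_1}qe^{\pm2ikx}dx+\int_{x_0}^{x_1}\mu_y(y,k)\int_y^{x_1}qe^{\pm2ikx}dx\,dy.$$
If $\int_{x_0}^{x_1}|v|\le1$, Plancherel's theorem bounds the $L^2(dk)$ norm of this expression by $C\|q\|_{L^2(x_0,x_1)}$. Divide $I$ into at most $1+\|v\|_{L^1(I)}$ such intervals and apply the Cauchy–Schwarz inequality. $\square$

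Integrating (1.4) along a segment, we obtain

$$\|S(v)-S(v')\|_\infty\lesssim\|v-v'\|_1,\qquad \|S(v)-S(v')\|_2\lesssim(1+\|v\|_1+\|v'\|_1)^{1/2}\|v-v'\|_2.\tag{3.2}$$

Fix $\nu=300$. We say that a real Schwartz function $v$ is *$M$-admissible at time $t$* if

$$\|v\|_{H^{2\nu}}\le M,\qquad\|\langle x\rangle^\nu v\|_2\le Mt^\nu,\tag{3.3}$$

$$|a|\ge1/M\ \text{ in }\overline{\mathbb C_+},\qquad\|a-1\|_{H^{3/5}}+\|\tilde b\|_{H^{3/5}}\le M.\tag{3.4}$$

Note that (3.3) implies $\|v\|_1\lesssim t^{1/2}$, and that (3.4) implies $\|\tilde r\|_{\mathcal B}\le C(M)$.

**Lemma 3.5.** *Let $v$ be solitonless and satisfy (3.3), with $t\ge2$. If $\lambda\ge t^{1.01}$, the Fourier transforms of $a-1$ and $\tilde b$ have norm at most $C(M)\lambda^{-2}$ in $L^2(|s|\ge\lambda)$.*

*Proof.* Let $a_1,b_1$ be the coefficients of the restriction of $v$ to $|x|\le\lambda/16$. By (1.3), $a_1-1$ and $b_1$ have frequencies in $[-\lambda/4,\lambda/4]$. By (3.2) and (3.3),
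$$\|a-a_1\|_2+\|b-b_1\|_2\lesssim t^{1/4}(t/\lambda)^\nu\le\lambda^{-2}.$$
This proves the claim for $a$.

Let $\zeta\in C_0^\infty(-1,1)$ equal $1$ near $0$, and put $k_1=(\lambda/100t)^{1/2}$. By (1.5),
$$\|(1-\zeta(k/k_1))\,b\|_2\lesssim k_1^{-2\nu}\lesssim\lambda^{-2}.$$
So $\tilde b=\zeta(k/k_1)e^{-8ik^3t}b_1+O(\lambda^{-2})$ in $L^2$. Since $24tk_1^2\le\lambda/4$, repeated integration by parts shows that the Fourier transform of $\zeta(k/k_1)e^{-8ik^3t}$ has norm $O(\lambda^{-2})$ in $L^1(|s|\ge\lambda/2)$. Young's inequality completes the proof. $\square$

**Proposition 3.6.** *For every $M$ there are $M'$ and $t_*$ with the following property. Let $v$ be a real solution, $C^1$ in time with Schwartz values, of*

$$v_t+(v_{xx}+f(v))_x=h,\qquad\|\langle x\rangle^\nu h(t)\|_{H^{2\nu}}\le t^{-3},\tag{3.7}$$

*on an interval with left endpoint $t_0\ge t_*$. If $v(t_0)$ is $M$-admissible at time $t_0$, then $v(t)$ is $M'$-admissible at time $t$ throughout the interval. If the interval is $[t_0,\infty)$, there is a solution $v_\infty$ of mKdV such that (1.13) and (1.14) hold for $t\ge t_0$, with $v$ in place of $u_{\rm rad}$.*

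*Proof.* By continuity it is enough to assume $2M'$-admissibility on an interval $[t_0,t']$ and to deduce $M'$-admissibility there. The constants implied by $\lesssim$ may depend on $M'$, but not on $t_0$ or $t'$. By the Decay Lemma,

$$|v(t,x)|\lesssim\ell(t,x)\log(t+|x|),\qquad \|v(t)\|_\infty\lesssim t^{-1/3}\log t.\tag{3.8}$$

We will use Kato's identity, valid for a smooth weight $\phi(x)$ of polynomial growth:

$$\frac d{dt}\int\phi v^2=\int\Big(-3\phi'v_x^2+\phi'''v^2+2\phi'\Big(vf(v)-\int_0^vf\Big)+2\phi vh\Big)dx.\tag{3.9}$$

**Step 1 (Sobolev and weighted norms).** Let $n\le2\nu$. Only the terms $h-g(v)_x$ contribute to $dE_n/dt$. Integration by parts and the usual commutator estimate give
$$\Big|\int\partial^nv\;\partial^n\big(g'(v)v_x\big)\Big|\lesssim\|\partial_x g'(v)\|_\infty+\|g'(v)\|_{H^n}\|v_x\|_\infty\lesssim\|v\|_\infty^3\|v_x\|_\infty.$$
The contribution of $g$ through $p_n$ is bounded by $C\|g(v)\|_{H^n}\lesssim\|v\|_\infty^4$. Also $\|v_x\|_\infty^2\lesssim\|v\|_\infty\|v_{xx}\|_\infty$. Hence (3.8) gives $|dE_n/dt|\lesssim t^{-9/8}$.

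For large $t_*$, each $E_n$ therefore changes by at most $1$. Thus $\|v\|_{H^{2\nu}}\le M_1$, where $M_1$ depends only on $M$.

Next take $\phi=\langle x\rangle^{2\nu}$ in (3.9), and put $Y=\|\langle x\rangle^\nu v\|_2$. The interpolation inequality (see [NP])
$$\int\langle x\rangle^{2\nu-1}(v^2+v_x^2)\le CY^{2-1/\nu}\|v\|_{H^{2\nu}}^{1/\nu}$$
yields

$$\Big|\frac d{dt}(1+Y^2)^{1/(2\nu)}\Big|\le C(M_1).\tag{3.10}$$

So (3.3) holds with a constant that depends only on $M$.

**Step 2 (increments in $L^2$).** Let $t_0\le T\le T'\le\min(2T,t')$. Let $\Delta$ denote the increment of the pair $(a,\tilde b)$ between the times $T$ and $T'$. We claim that

$$\|\Delta\|_2\lesssim T^{-2/3}\log^6T.\tag{3.11}$$

By (1.3) and (1.4), for each $k$,
$$|\partial_ta|+|\partial_t\tilde b|\le C\,\Big|\int\big(h-g(v)_x\big)\,m^{-1}Jm\,dx\Big|.$$
By Lemma 3.1, the contribution of $h$ to $\|\Delta\|_2$ is $O(T^{-7/4})$.

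For the other term, let $R=2^jT^{1/3}$ with $j\ge0$. Put $D_R=\{R\le|x|\le2R\}$ for $j\ge1$, and $D_R=\{|x|\le2R\}$ for $j=0$. By (3.8),
$$\|v\|_{L^\infty(D_R)}\lesssim(TR)^{-1/4}\log R,\qquad 1+\|v\|_{L^1(D_R)}\lesssim T^{-1/4}R^{3/4}\log R.$$
Taking $\phi=\tanh(x/R)$ in (3.9), we find
$$\frac1R\int_T^{T'}\!\!\int_{D_R}v_x^2\,dx\,dt\lesssim1+\frac T{R^3}+\frac TR\sup_{T\le t\le T'}\|v(t)\|_\infty^2\lesssim\log^2R.$$
Since $|g(v)_x|\lesssim v^4|v_x|$, it follows that
$$\int_T^{T'}\|g(v)_x\|_{L^2(D_R)}\,dt\lesssim(TR)^{-1}(TR)^{1/2}\log^5R.$$
By Lemma 3.1, the region $D_R$ contributes at most $CT^{-5/8}R^{-1/8}\log^6R$ to $\|\Delta\|_2$. Summing over $R$ gives (3.11).

**Step 3 (increments in $H^{3/5}$).** Split the frequencies of $\Delta$ at $\lambda=(2T)^{1.01}$. By (3.11) and Lemma 3.5,

$$\|\Delta\|_{H^{3/5}}\lesssim\lambda^{3/5}\|\Delta\|_2+\lambda^{-1}\lesssim T^{-1/20}.\tag{3.12}$$

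Summing over dyadic $T$, we see that $(a,\tilde b)$ changes on $[t_0,t']$ by $O(t_0^{-1/20})$ in $H^{3/5}$, and hence also in $L^\infty$. By the maximum principle, the same bound holds for the change of $a$ in $\overline{\mathbb C_+}$. For large $t_*$, (3.4) therefore holds with constant $2M$.

We choose $M'$ larger than $2M$ and the constants from Step 1, and then choose $t_*$. This proves the first assertion.

**Step 4 (the limit).** Suppose the interval is $[t_0,\infty)$. Let $V_T$ be the solution of mKdV with $V_T(T)=v(T)$. Its reflection coefficient at time $t$ is $\tilde r(T)e^{8ik^3t}$.

Let $T\le T'\le2T$. Use (3.11) on $|k|\le T^{1/100}$ and (1.5) on the complement. This gives $\|\tilde r(T')-\tilde r(T)\|_1\lesssim T^{-0.65}$. By part (ii) of the Decay Lemma,

$$\sup_t\|V_{T'}(t)-V_T(t)\|_\infty\lesssim T^{-0.65}.\tag{3.13}$$

The functions $V_T$ are uniformly bounded in $H^{2\nu}$, and (3.10) applies to them. So for $0\le t\le T$, both $V_T(t)$ and $V_{T'}(t)$ have norm $O(T^{-3})$ in $L^2(|x|\ge T^{1.01})$. Together with (3.13) this gives
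$$\|V_{T'}(t)-V_T(t)\|_2\lesssim T^{0.505-0.65}\le T^{-1/8},\qquad 0\le t\le T.$$
Thus $V_T$ converges to a solution $v_\infty$ of mKdV. Since $v(t)=V_t(t)$, summation over $T=2^jt$ gives (1.14). The Decay Lemma applies to $V_T(t)$ for all $t\ge2$, uniformly in $T$, and this gives (1.13). $\square$

We now turn to the solitary waves, and assume until the end of the proof that $N\ge1$. Put
$$c_j^0=4\kappa_j^2,\qquad\sigma=c_1^0/3,\qquad \|w\|_{(\beta)}=\|e^{\beta x}w\|_2.$$
Here $\beta>0$ is fixed and sufficiently small in terms of $u_0$. In particular we require $2\beta<\beta_0$, $4\beta<\kappa_1$ and $8\beta^2<\sigma$. Fix a smooth function $\vartheta$ with $\vartheta=1$ on $x\le0$ and $\vartheta=0$ on $x\ge1$. Let $u^0$ be the solution of mKdV with data $u_0$.

**Lemma 3.14.** *There are constants $M_0,M$ and a sum of mKdV solitons*
$$U^0=\sum_{j=1}^N\pm2\kappa_j\operatorname{sech}2\kappa_j(x-x_j^0-c_j^0t)$$
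*such that, for all large $t$,*

$$\|u^0(t)-U^0(t)\|_{(\beta)}\le\tfrac12M_0e^{\beta\sigma t},\tag{3.15}$$

*and $v^0(t)=\vartheta(x-2\sigma t)\,u^0(t)$ is $M$-admissible at time $t$.*

*Proof.* Let $a_0,b_0$ be the coefficients of $u_0$, and let $r_0=b_0/a_0$. We use the Marchenko equation (see [W], [S]). Its kernel is the real function $\Omega=\Omega^s+\Omega^r$, where
$$\Omega^s(y)=\sum_j\gamma_je^{8\kappa_j^3t-\kappa_jy},\qquad\Omega^r(y)=\frac1{2\pi}\int r_0(k)e^{8ik^3t+iky}dk,$$
and the $\gamma_j$ are real and nonzero. Let $\mathcal H$ be the self-adjoint operator on $L^2(0,\infty)$ with kernel $\Omega(2x+y+z)$, and put $\Omega_x=\Omega(2x+\cdot)$. Then
$$(1+i\mathcal H)K=\Omega_x,\qquad u^0(t,x)=-2\operatorname{Re}K(0).$$

Replacing $\Omega$ by $\Omega^s$ gives a solution $K^s$ and an exact $N$-soliton $u^s$. The explicit formula for $u^s$ shows that $|u^s-U^0|\lesssim e^{-\gamma_0(t+|x|)}$ for suitable signs and phases $x_j^0$. Here $\gamma_0>0$ depends only on $u_0$, and we take $\beta<\gamma_0$.

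The function $K^s$ lies in the fixed finite-dimensional space spanned by the $e^{-\kappa_jy}$. Its Fourier transform is a linear combination of $1$ and the components of a normalized Jost solution, so it is bounded by unitarity. Hence $\|K^s\|_2\lesssim1$, uniformly in $x$ and $t$.

Moving the contour to $\operatorname{Im}k=\beta$ gives $|\Omega^r(y)|\lesssim e^{8\beta^3t-\beta y}$ for $t\ge1$. With $\langle\cdot,\cdot\rangle$ the bilinear pairing, we have
$$K-K^s=(1+i\mathcal H)^{-1}(\Omega_x^r-i\mathcal H^rK^s),$$
$$K(0)-K^s(0)=\Omega^r(2x)-i\langle\Omega^r_x,K+K^s\rangle-\langle K^s,\mathcal H^rK\rangle.$$
Since $\|(1+i\mathcal H)^{-1}\|\le1$, it follows that $|u^0-u^s|\lesssim e^{-2\beta(x-\sigma t)}$ for $x\ge\sigma t$. On $x\le\sigma t$ we use conservation of mass. This proves (3.15).

The function $v^0$ satisfies (3.3), by (1.5) and by (3.10) applied to $u^0$. To prove (3.4), cut the line at $2\sigma t+1$ and at the midpoints between consecutive solitons. The matrix $S(u^0(t))$ is the ordered product of the matrices of the pieces. By (3.15), the first piece differs from $v^0(t)$, and each other piece from one soliton, by $O(e^{-\gamma t})$ in $L^1\cap L^2$.

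Put $\Pi=\prod_j(k-i\kappa_j)/(k+i\kappa_j)$. By (1.3) and (3.2), the coefficients of $v^0(t)$ satisfy
$$a=a_0/\Pi+O(e^{-\gamma t}),\qquad\tilde b=\Pi\,b_0+O(e^{-\gamma t})\qquad\text{in }L^2\cap L^\infty.$$
The function $a_0/\Pi$ is bounded away from zero in $\overline{\mathbb C_+}$. By the maximum principle, so is $a$ for large $t$. Finally, $a_0/\Pi-1$ and $\Pi b_0$ belong to $H^1$. Splitting frequencies at $t^{1.01}$ and using Lemma 3.5, we obtain the $H^{3/5}$ bound in (3.4). $\square$

For small $g$ and for $c$ near $c_j^0$, the equation $Q''+f(Q)=cQ$ has a unique even homoclinic solution $Q_{j,c}$ near the $j$-th profile in $U^0$. It depends smoothly on $c$. As $g\to0$ it converges to $\pm\sqrt c\operatorname{sech}\sqrt c\,x$, together with the derivatives in $x$ and $c$ that we use, uniformly with the weight $e^{\kappa_1|x|}$.

A *train* is a function
$$U=\sum_jQ_{j,c_j}(x-x_j-c_jt).$$
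It is an *$\eta$-train* if $|c_j-c_j^0|+|x_j-x_j^0|\le\eta$ for all $j$. The difference $w=u-U$ satisfies

$$w_t+w_{xxx}+(Ww+G)_x=0,\tag{3.16}$$

where
$$W=\int_0^1f'(U+sw)\,ds,\qquad G=f(U)-\sum_jf\big(Q_{j,c_j}(x-x_j-c_jt)\big).$$
The coefficient $W$ is uniformly bounded. For small $\eta$, the function $G$ and its derivatives are $O(e^{-\gamma_1(t+|x|)})$, with $\gamma_1>0$ depending only on $u_0$. We take $\beta<\gamma_1$, so that $\|e^{\beta x}G\|_{H^{2\nu+2}}\le C$.

For any equation of the form (3.16), the function $z=e^{\beta x}w$ satisfies
$$\frac d{dt}\|z\|_2^2=-6\beta\|z_x\|_2^2+2\beta^3\|z\|_2^2+2\int(z_x+\beta z)(Wz+e^{\beta x}G).$$
Hence, for $s\le t\le s+\tau$,

$$\|w(t)\|_{(\beta)}\le C(\tau,\beta,\|W\|_\infty)\Big(\|w(s)\|_{(\beta)}+\sup_{[s,s+\tau]}\|G\|_{(\beta)}\Big).\tag{3.17}$$

We also need the following result of Pego and Weinstein [PW, §§3–4]. It combines their semigroup estimate with their analysis of the Evans function for mKdV.

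**(3.18)** Let $Q_c^0=\pm\sqrt c\operatorname{sech}\sqrt c\,x$, let $0<\beta<\sqrt{c/3}$, and let $\sigma_0>\beta^2$. There is a constant $C_0$ such that every solution of $w_t+w_{xxx}+(6Q_c^0(x-ct)^2w)_x=0$ with $\|w(0)\|_{(\beta)}<\infty$ has the form
$$w=(\xi\,\partial_y+\xi'\partial_c)\,Q_c^0(x-y-ct)\big|_{y=0}+w^\flat,$$
where $|\xi|+|\xi'|\le C_0\|w(0)\|_{(\beta)}$ and $\|w^\flat(t)\|_{(\beta)}\le C_0e^{\beta\sigma_0t}\|w(0)\|_{(\beta)}$ for $t\ge0$.

**Lemma 3.19.** *There are $\tau\ge1$ and $\eta>0$ with the following property. Let $\varepsilon\le\eta$ and $s\ge1/\eta$, and let $U$ be an $\eta$-train. Suppose that $w=u-U$ satisfies*
$$\|w(s)\|_{(\beta)}\le M_0e^{\beta\sigma s},\qquad\|w(t)\|_\infty\le\eta\quad\text{for }s\le t\le s+\tau.$$
*Then there is a train $U'$, whose parameters differ from those of $U$ by at most $Ce^{-\gamma s}$, such that $\|U'-U\|_{(\beta)}\le Ce^{\beta\sigma s}$ on $[s,s+\tau]$ and*
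$$\|(u-U')(s+\tau)\|_{(\beta)}\le M_0e^{\beta\sigma(s+\tau)}.$$

*Proof.* Take $\sigma_0=\sigma/2$ in (3.18), with one constant $C_0\ge1$ for all the speeds $c_j^0$. Fix $\tau$ so that
$$(2N+1)\,C_0\,e^{\beta\sigma\tau/2}\le\tfrac12e^{\beta\sigma\tau}.$$
Put $X=M_0e^{\beta\sigma s}$. Below, $o(1)$ refers to the limit $\eta\to0$ with $\tau$ fixed.

The centers $y_j=x_j+c_js$ are at least a distance $d$ apart, where $d$ is a fixed positive multiple of $s$. Divide the line into the $N$ intervals $|x-y_j|\le d/4$ and the $N+1$ complementary intervals. Restrict $w(s)$ to each interval, and let the restriction evolve by
$$\partial_tw_i+\partial_x^3w_i+(W_iw_i)_x=0.$$
For the interval around $y_j$ we take $W_i=6Q^0_{c_j^0}(x-y_j-c_j^0(t-s))^2$. For a complementary interval we take $W_i=0$.

Within distance $d/8$ of the $i$-th interval we have $W-W_i=o(1)$ uniformly. Outside this neighborhood, $w_i$ has $\|\cdot\|_{(\beta)}$ norm $O(e^{-\beta d/16}X)$. This follows from (3.17), with the exponent $3\beta/2$ on the right of the interval and $\beta/2$ on its left. Hence $\|(W-W_i)w_i\|_{(\beta)}=o(1)X$. Also $\|G\|_{(\beta)}=o(1)X$. Applying (3.17) to $w-\sum w_i$ gives
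$$\Big\|w-\sum_iw_i\Big\|_{(\beta)}=o(1)X\quad\text{on }[s,s+\tau].$$

The pieces with $W_i=0$ grow at most by the factor $e^{\beta^3\tau}\le e^{\beta\sigma\tau/2}$. To the other pieces we apply (3.18), after a translation. This gives coefficients with
$$|\xi_j|+|\xi_j'|\le C_0e^{-\beta y_j}X\le Ce^{-\beta\sigma s}.$$
Define $U'$ by moving the $j$-th center at time $s$ by $\xi_j$ and changing the $j$-th speed by $\xi'_j$. By Taylor's formula, $U'-U$ equals the sum of the derivative terms in (3.18), up to an error $o(1)X$ in $\|\cdot\|_{(\beta)}$. Therefore
$$\|(u-U')(s+\tau)\|_{(\beta)}\le\big((2N+1)C_0e^{\beta\sigma\tau/2}+o(1)\big)X\le e^{\beta\sigma\tau}X$$
for small $\eta$. The other assertions follow from the bound on $\xi_j,\xi_j'$. $\square$

We can now complete the proof of the theorem. Set
$$v(t,x)=\vartheta(x-2\sigma t)\,u(t,x),\qquad t_n=t_0+n\tau.$$
We choose $t_0$ large first, and then $\varepsilon$ small. The constants in the induction below do not depend on $t_0$ or $n$.

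**Step 1 (the initial time).** As $\varepsilon\to0$, $u$ converges to $u^0$ in $L^2$, uniformly on $[0,t_0]$, by the energy estimate for the difference. On this interval $u$ stays bounded in $H^{2\nu+2}$, and in $L^2$ with the weights $\langle x\rangle^{\nu+1}$ and $e^{2\beta x}$. By interpolation, $u\to u^0$ also in the norms of (3.3) and in $\|\cdot\|_{(\beta)}$.

Let $U_0$ be the train with parameters $c_j^0,x_j^0$. By Lemma 3.14, for small $\varepsilon$ we have
$$\|(u-U_0)(t)\|_{(\beta)}\le M_0e^{\beta\sigma t}\quad\text{on }[t_0-1,t_0].$$
By (3.2) and Lemma 3.5, $v(t_0)$ is also $2M$-admissible at time $t_0$.

**Step 2 (induction).** Suppose that $\eta$-trains $U_0,\dots,U_n$ have been constructed by successive applications of Lemma 3.19, so that

$$\|(u-U_n)(t_n)\|_{(\beta)}\le M_0e^{\beta\sigma t_n}.\tag{3.20}$$

Suppose also that $v$ satisfies (3.7) on $[t_0,t_n)$. Put $w=u-U_n$. Then $\|w(t)\|_{(\beta)}\le Ce^{\beta\sigma t}$ on $[t_n-1,t_{n+1}]$. For $t\ge t_n$ this follows from (3.17). For $t\le t_n$ it follows from the previous stage and the bound on $U_n-U_{n-1}$, or from Step 1 if $n=0$.

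Moser's inequality on unit intervals, together with the uniform bound on $u$, gives
$$\|e^{\beta x}(f(U_n+w)-f(U_n))\|_{H^j}\le C\|e^{\beta x}w\|_{H^j},\qquad j\le2\nu+2.$$
So $z=e^{\beta x}w$ satisfies
$$\frac d{dt}\|z\|_{H^j}^2+\beta\|z_x\|_{H^j}^2\le C\big(\|z\|_{H^j}^2+1\big).$$
Integrating over successive subintervals of $[t_n-1,t_n]$, we gain one derivative at a time. Thus

$$\|e^{\beta x}(u-U_n)(t)\|_{H^{2\nu+2}}\le Ce^{\beta\sigma t},\qquad t_n\le t\le t_{n+1}.\tag{3.21}$$

The force $h=v_t+(v_{xx}+f(v))_x$ is supported in $[2\sigma t,2\sigma t+1]$. After substituting (1.1), it involves at most two $x$-derivatives of $u$. On this interval both $U_n$ and, by (3.21), $u-U_n$ are $O(e^{-\gamma t})$ in $H^{2\nu+2}$. Hence (3.7) holds on $[t_0,t_{n+1}]$ if $t_0$ is large.

Proposition 3.6 and the Decay Lemma now give $\|v(t)\|_\infty\le Ct^{-1/3}\log t$ up to time $t_{n+1}$. Moreover, by (3.21),

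$$|u-U_n-v|=\big|(1-\vartheta)(u-U_n)-\vartheta\,U_n\big|\le Ce^{-\gamma(t+|x|)},\qquad t_n\le t\le t_{n+1},\tag{3.22}$$

where $\vartheta=\vartheta(x-2\sigma t)$. So $\|w\|_\infty\le\eta$ on $[t_n,t_{n+1}]$ if $t_0$ is large.

Lemma 3.19 therefore produces a train $U_{n+1}$ satisfying (3.20) at time $t_{n+1}$. The total change of the parameters so far is at most $C\sum_{i\le n}e^{-\gamma t_i}\le Ce^{-\gamma t_0}$. Hence $U_{n+1}$ is again an $\eta$-train, and the induction continues.

**Step 3 (conclusion).** The parameters of $U_n$ converge exponentially fast to limits $c_j,x_j$. Put $Q_j=Q_{j,c_j}$. By (3.22),
$$|u_{\rm rad}-v|\le Ce^{-\gamma(t+|x|)},\qquad t\ge t_0.$$
Proposition 3.6 applies on $[t_0,\infty)$ and gives (1.13) and (1.14). The interval $[2,t_0]$ affects only the constants. Finally, $|c_j-c_j^0|\le Ce^{-\gamma t_0}$, and $t_0$ may be taken arbitrarily large as $\varepsilon\to0$.

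If $N=0$, no cutoff is needed. By (1.3), (1.5) and (3.10), $u^0(t)$ is $M$-admissible for all $t\ge2$, for some $M$. As in Step 1, $u(t_0)$ is $2M$-admissible, and Proposition 3.6 applies to $v=u$ with $h=0$. This completes the proof of Theorem 1.11. $\square$

*Proof of Corollary 1.15.* Klaus and Shaw [KS] proved that for a single-lobe potential such as $\varphi$, the zeros of $a$ in $\mathbb C_+$ are purely imaginary and simple. Their number is the largest integer $N\geq0$ with $(N-\frac12)\pi<\int\varphi$. It remains to exclude real zeros.

At $k=0$ we have $a(0)=\cos\int\varphi\ne0$. For real $k\ne0$, let $\psi$ be the first column of the fundamental matrix of (1.2). The unit vector
$$\big(2\operatorname{Re}\psi_1\bar\psi_2,\ 2\operatorname{Im}\psi_1\bar\psi_2,\ |\psi_1|^2-|\psi_2|^2\big)$$
rotates about the axis $(0,\varphi(x)/k,1)$, and coincides with that axis at $x=-\infty$. The angle between the vector and the axis can change by at most the total angle through which the axis moves. This total is $2\arctan(\max\varphi/|k|)<\pi$. Hence at $x=+\infty$ the third component, which equals $2|a(k)|^2-1$, is greater than $-1$. Thus $\varphi$ is regular.

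The function $\lambda^{-1}u(\lambda^{-3}t,\lambda^{-1}x)$ has data $\varphi$ and solves (1.1) with nonlinearity $\lambda^{-3}f(\lambda u)=2u^3+g_\lambda(u)$. Since $f$ is odd, $g_\lambda(u)=O(u^5)$ at the origin, and $g_\lambda=O(\lambda^2)$ in $C^{702}[-L,L]$. So Theorem 1.11 applies for small $\lambda$. $\square$

**Remark.** The assumption $g=O(u^5)$ is needed chiefly in (3.11), where an exponent larger than $1/2$ is required to propagate half a derivative of $\tilde r$. For a quartic term the same count gives only about $T^{-1/4}$. To treat that case by this method, one would have to exploit the oscillation of $g(v)$ in time.

## References

[AKNS] M. J. Ablowitz, D. J. Kaup, A. C. Newell and H. Segur, *The inverse scattering transform: Fourier analysis for nonlinear problems*, Stud. Appl. Math. 53 (1974).

[CL] G. Chen and J. Liu, *Soliton resolution for the focusing modified KdV equation*, Ann. Inst. H. Poincaré C 38 (2021).

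[D] P. Deift, *Some open problems in random matrix theory and the theory of integrable systems*, arXiv:0712.0849.

[DZ1] P. Deift and X. Zhou, *A steepest descent method for oscillatory Riemann–Hilbert problems. Asymptotics for the MKdV equation*, Ann. of Math. 137 (1993).

[DZ2] P. Deift and X. Zhou, *Perturbation theory for infinite-dimensional integrable systems on the line. A case study*, Acta Math. 188 (2002).

[DZ3] P. Deift and X. Zhou, *A priori $L^p$ estimates for solutions of Riemann–Hilbert problems*, Int. Math. Res. Not. (2002).

[GPR] P. Germain, F. Pusateri and F. Rousset, *Asymptotic stability of solitons for mKdV*, Adv. Math. 299 (2016).

[HG] B. Harrop-Griffiths, *Long time behavior of solutions to the mKdV*, Comm. Partial Differential Equations 41 (2016).

[HN] N. Hayashi and P. I. Naumkin, *Large time behavior of solutions for the modified Korteweg–de Vries equation*, Int. Math. Res. Not. (1999).

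[K] T. Kato, *On the Cauchy problem for the (generalized) Korteweg–de Vries equation*, Adv. Math. Suppl. Stud. 8 (1983).

[KS] M. Klaus and J. K. Shaw, *On the eigenvalues of Zakharov–Shabat systems*, SIAM J. Math. Anal. 34 (2003).

[MM] Y. Martel and F. Merle, *Asymptotic stability of solitons of the gKdV equations with general nonlinearity*, Math. Ann. 341 (2008).

[MMT] Y. Martel, F. Merle and T.-P. Tsai, *Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations*, Comm. Math. Phys. 231 (2002).

[NP] J. Nahas and G. Ponce, *On the persistent properties of solutions to semi-linear Schrödinger equation*, Comm. Partial Differential Equations 34 (2009).

[PW] R. L. Pego and M. I. Weinstein, *Asymptotic stability of solitary waves*, Comm. Math. Phys. 164 (1994).

[S] P. C. Schuur, *Asymptotic Analysis of Soliton Problems*, Lecture Notes in Math. 1232, Springer, 1986.

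[W] M. Wadati, *The modified Korteweg–de Vries equation*, J. Phys. Soc. Japan 34 (1973).

[Z] X. Zhou, *The Riemann–Hilbert problem and inverse scattering*, SIAM J. Math. Anal. 20 (1989).
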